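# Căldăraru's conjecture in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calaque, Rossi and Van den Bergh proved that, in characteristic zero, the Hochschild–Kostant–Rosenberg maps twisted by the square root of the Todd class form an isomorphism of precalculi. We prove this over any ring in which an explicit factorial is invertible, and we include Connes' operator. In particular, Căldăraru's conjecture on cup and cap products holds for every smooth $d$-dimensional variety in characteristic $p>d+1$. In the general setting of the theorem, this bound is optimal for every prime.

## 1. Introduction

### Known results

Kontsevich [Ko] discovered that the Hochschild–Kostant–Rosenberg (HKR) map becomes multiplicative after a twist by $\sqrt{\mathrm{td}}$. A proof, which also covers the bracket, is in [CV]. Căldăraru [Ca] conjectured the corresponding statement for the action on Hochschild homology. This was proved in [CRV, Theorem 1.1]: for a locally free Lie algebroid on a ringed site over a field of characteristic zero, the twisted HKR maps preserve cup product, bracket, cap product and Lie derivative in the derived category of sheaves.

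Other work treats Connes' operator [DTT, Wi], other possible twists [DRW], and the full calculus of a dg manifold [LSX]. All these results use formality theorems and require characteristic zero.

In characteristic $p$, the general results I know concern the HKR decomposition itself. It holds in dimension $d<p$ [Ye], and for proper varieties with $d=p$ [AV]. It can fail for $d=2p$ [ABM]. The theorem of [CRV] spreads out to the reductions of a fixed variety at unspecified large primes, but this gives nothing for a given prime or for varieties that do not lift.

### New results

Let $k$ be a commutative ring and $(X,\mathcal O)$ a site with a sheaf of commutative $k$-algebras. Let $D(k_X)$ be the derived category of sheaves of $k$-modules, with tensor product $\otimes_k^{L}$.

We work with a *smooth formal groupoid* of dimension $d\ge1$ on $(X,\mathcal O)$, defined in §2. Smooth $k$-schemes give examples, as do locally free Lie algebroids in characteristic zero. Such a groupoid has a tangent bundle $T$, forms $\Omega^n$, and complexes $\mathcal D$ and $\mathcal C$ of Hochschild cochains and chains. Put
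$$S=\bigoplus_n\Lambda^nT[-n],\qquad A=\bigoplus_n\Omega^n[n].$$
Both $(S,A)$ and $(\mathcal D,\mathcal C)$ are *calculi* in $D(k_X)$. They carry a cup product, a bracket, a cap product $\iota$, a Lie derivative $L$, and a fifth operation: the de Rham differential $\mathbf d$ on $A$ and Connes' operator $B$ on $\mathcal C$.

Let $\mathrm{at}_T$ be the Atiyah class and $a_n=\operatorname{tr}(\mathrm{at}_T^n)\in H^n(X,\Omega^n)$. For $\lambda\in k$ put
$$h(s)=\tfrac12\log\frac{e^{s/2}-e^{-s/2}}{s},\qquad 
\tau=\exp\big(\lambda a_1-\operatorname{tr}h(\mathrm{at}_T)\big)\in \mathbb H^0(X,A).$$
For $\lambda=1/4$ this is $\sqrt{\mathrm{td}}$. Its terms of degree at most $N$ are defined once $(N+1)!$ is invertible.

**Theorem A.** *Let $N\ge d$, and let $(N+1)!$ be invertible in $k$. Assume one of the following:*

*(i) $H^n(X,E)=0$ for all $n>N$ and all direct sums $E$ of vector bundles;*

*(ii) $N\ge 2d+2$.*

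*Then for every $\lambda\in k$ the maps*
$$\Theta^\bullet=\mathrm{hkr}^\bullet\circ\iota_\tau:S\to\mathcal D,\qquad 
\Theta_\bullet=\tau\wedge\mathrm{hkr}_\bullet:\mathcal C\to A$$
*are isomorphisms in $D(k_X)$ that intertwine all five operations.*

Case (ii) contains [CRV, Theorem 1.1] and replaces characteristic zero by invertibility of $(2d+3)!$. Case (i) gives the following.

**Corollary B.** *Let $X$ be a smooth variety of dimension $d$ over a field of characteristic $p>d+1$. Alternatively, let $X$ be smooth and proper of relative dimension $d$ over a noetherian ring in which $(d+1)!$ is invertible. The HKR maps twisted by $\sqrt{\mathrm{td}}$ give an isomorphism of calculi*
$$\Big(\bigoplus H^i(X,\Lambda^jT),\ \bigoplus H^i(X,\Omega^j)\Big)\cong\big(HH^\bullet(X),HH_\bullet(X)\big).$$

Every prime $p\le d+1$ occurs in the denominator of a Todd polynomial of degree at most $d$. So the corollary covers every characteristic in which the universal formula is defined. The restriction is also forced by examples.

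**Theorem C.**

1. *Let $p$ be prime and $d\ge p-1$. There is a smooth formal groupoid of dimension $d$ over $\mathbb F_p$, satisfying (i) with $N=d$, for which $S$ and $\mathcal D$ are not isomorphic as algebras in $D(k_X)$.*
2. *There is a smooth projective surface in characteristic $2$ for which $HH^\bullet(X)$ and $\bigoplus H^i(X,\Lambda^jT)$ are not isomorphic as graded rings.*

For $d=p-1$, the HKR maps in part 1 are still isomorphisms of complexes. I do not know whether a variety can give a counterexample with $p=d+1$. I make no claim that the bound in (ii) is optimal, or about $L_\infty$-formality.

### Method

We use the Lie algebra $T[-1]$ and its relation to Hochschild cochains [Ka, Ma, Ra, RW]. Inside the derived category, we run the Kashiwara–Vergne argument for Duflo's theorem [KV, AM], with denominators controlled by [APS]. This gives the cup and cap products. When there is a volume form, the bracket follows from the calculus identities. We reduce to that case by the divergence-free lift of Khudaverdian and Voronov [KhV].

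## 2. Formal groupoids and their calculi

A **smooth formal groupoid of dimension $d$** is a functor $I\mapsto P_I$ from nonempty finite sets to sheaves of commutative $k$-algebras, with $P_{\mathrm{pt}}=\mathcal O$, satisfying the condition below. One should think of $P_I$ as the functions on the nerve.

Let $\mathcal O_i\subset P_I$ be the copy of $\mathcal O$ given by $i\in I$. Put $J=P_{01}$ and $\mathfrak m=\ker(J\to\mathcal O)$. For $t\in J$, let $t_{ij}$ be its image under $0\mapsto i$, $1\mapsto j$. We require that locally there are $t^1,\dots,t^d\in\mathfrak m$ with
$$P_I=\mathcal O_i[[\,t^a_{ij}:1\le a\le d,\ j\in I\setminus\{i\}\,]]\qquad\text{for all } I \text{ and } i\in I.$$
Put $\Omega^1=\mathfrak m/\mathfrak m^2$, $\Omega^n=\Lambda^n\Omega^1$ and $T=(\Omega^1)^\vee$.

For a smooth scheme, $P_I$ is the completion of $\mathcal O_{X^I}$ along the diagonal. For a Lie algebroid in characteristic zero, $J$ is its jet algebra, which is a formal groupoid by [CRV2].

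**Operations.** The chain complex $\mathcal C$ is the normalization of $n\mapsto P_{0\dots n}$, whose faces merge cyclically adjacent indices. The cochain complex $\mathcal D$ is its continuous $\mathcal O_0$-linear dual.

For $v\in I$ we have $P_{I\sqcup K}=P_I\hat\otimes_{\mathcal O_v}P_{\{v\}\sqcup K}$. So, for ordered $K$, a cochain of degree $|K|$ defines a contraction $P_{I\sqcup K}\to P_I$ at $v$. The usual Hochschild operations are built by merging, inserting and permuting tensor factors and by evaluating cochains. They all make sense here if evaluation means inserting a new index and contracting at it.

They satisfy the usual identities for the same reason as in [CRV, §§3.3–3.4]. Adjoin an index $*$. Then $P_{*0\dots n}$ is the completed Hochschild complex of the $\mathcal O_*$-algebra $P_{*0}\cong J$. A cochain gives the polydifferential operator $P_{*1\dots n}\to P_{*01\dots n}\to P_{*0}$. This embeds $\mathcal C$ and $\mathcal D$ in the Hochschild complexes of $J/\mathcal O$, compatibly with all the operations.

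In particular, up to the signs fixed by one's conventions,
$$L_P=[B,\iota_P],\qquad \iota_{[P,Q]}=[L_P,\iota_Q]\tag{1}$$
hold as identities of morphisms in $D(k_X)$. Indeed, the standard homotopies for (1) are operations of the above kind with integer coefficients [Ge, TT, Kw].

**HKR maps.** The complex $\mathcal C$ is the completed bar construction of the augmented $\mathcal O$-algebra $J$, so $\mathcal C_n=\mathfrak m^{\hat\otimes n}$. Hence $\mathcal D$ is a dg $\mathcal O$-bialgebra, with the cup product and the coproduct dual to the shuffle product. With Koszul signs,
$$\langle \iota_Pc,Q\rangle=\pm\langle c,P\cup Q\rangle .\tag{2}$$

Locally, grading by degree in the $t^a$ gives $\mathcal C=\prod_w\mathcal C(w)$ and $\mathcal D=\bigoplus_w\mathcal C(w)^\vee$. Each $\mathcal C(w)$ is a bounded complex of finite free modules, homotopy equivalent to $\Omega^w[w]$. Thus $\mathcal D$ is K-flat, and the cohomology sheaves of $\mathcal D$ and $\mathcal C$ are $S$ and $A$. We give $(S,A)$ the induced operations. For schemes and Lie algebroids, these form the usual Cartan calculus.

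If $d!$ is invertible, define
$$\mathrm{hkr}_\bullet[b_1|\cdots|b_n]=\tfrac1{n!}\,\bar b_1\wedge\dots\wedge\bar b_n\quad(n\le d),$$
and let it be zero for $n>d$. This is a quasi-isomorphism of algebras $\mathcal C\to A$. Its transpose $\mathrm{hkr}^\bullet:S\to\mathcal D$ is a quasi-isomorphism of coalgebras. Moreover, $\mathbf d$ is a derivation, $\mathbf df=f_1-f_0 \bmod \mathfrak m^2$ for $f\in\mathcal O$, and
$$\mathrm{hkr}_\bullet\circ B=\mathbf d\circ\mathrm{hkr}_\bullet.\tag{3}$$
These last facts are classical for the power series algebra $J/\mathcal O$, and they restrict along the embedding above.

## 3. The Atiyah Lie algebra

Assume that $d!$ is invertible. Let $\mathcal V\subset D(\mathcal O)$ be the full subcategory of finite sums of shifted vector bundles. It is a rigid symmetric monoidal category. Unadorned tensor products are over $\mathcal O$. Put $V=\Omega^1[1]$ and $\mathfrak g=V^\vee=T[-1]$.

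For any complex $E$, the jet sequence
$$0\to\Omega^1\otimes E\to (J/\mathfrak m^2)\otimes_{\mathcal O_1}E\to E\to0\tag{4}$$
defines $\mathrm{at}_E:E\to V\otimes E$, or equivalently $\rho_E:\mathfrak g\otimes E\to E$. As usual, these maps are natural for all morphisms of $\mathcal V$ and satisfy the Leibniz rule on tensor products.

We write morphisms of $\mathcal V$ using elements, as for finite-dimensional vector spaces. A repeated index, with $e_i$ a "basis" of $\mathfrak g$ and $e^i$ its dual, denotes coevaluation. All signs are supplied by the symmetry of $\mathcal V$.

**Lemma 1.** *Let $j:\mathfrak g\to\mathcal D$ be the inclusion. The commutator $\mathfrak g\otimes\mathfrak g\to\mathcal D$ for the cup product equals $j\circ\rho_{\mathfrak g}$, up to a universal sign.*

*Proof.* Consider the subcomplex
$$\mathcal K=\big[(\mathfrak m/\mathfrak m^3)^\vee\to(\mathrm{Sym}^2\Omega^1)^\vee\big]\subset\mathcal D$$
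in degrees $1$ and $2$. The map $\mathfrak g\to\mathcal K$ is a quasi-isomorphism. The commutator is $\pm(v\otimes w+w\otimes v)$ and lands in $\mathcal K$. It is therefore $j$ composed with an extension class.

Dually, and up to sign, that class is the pushout of
$$0\to\mathrm{Sym}^2\Omega^1\to\mathfrak m/\mathfrak m^3\to\Omega^1\to0$$
along $ab\mapsto a\otimes b+b\otimes a$. Since $P_{012}=P_{01}[[t_{12}]]$, the module of continuous differentials of $J/\mathcal O_0$ is $J\otimes_{\mathcal O_1}\Omega^1$. The relative differential $\mathfrak m/\mathfrak m^3\to(J/\mathfrak m^2)\otimes_{\mathcal O_1}\Omega^1$ identifies the pushout with (4) for $E=\Omega^1$. ∎

Choose the sign convention for $\mathrm{at}$ so that the sign in Lemma 1 is $+$. Since $h$ is even, this at most replaces $\lambda$ by $-\lambda$.

Put $[v,w]=\rho_v(w)$. This bracket is antisymmetric, because $j$ is a split monomorphism by HKR. Naturality of $\rho$ for the morphism $\rho_E$ gives $[\rho_v,\rho_w]=\rho_{[v,w]}$. Thus $\mathfrak g$ is a Lie algebra in $\mathcal V$, it acts on every object, and every morphism is equivariant.

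Let $\chi=\operatorname{Tr}\circ\operatorname{ad}:\mathfrak g\to\mathcal O$, where $\operatorname{Tr}$ is the categorical trace. It vanishes on brackets.

**Lemma 2.** *Let $E,F\in\mathcal V$. The following hold in $D(k_X)$.*

*(a) The maps $\mathrm{at}_E\otimes1$ and $1\otimes\mathrm{at}_F$ vanish after precomposition with $E\otimes^L_kF\to E\otimes F$.*

*(b) $\rho_E=\chi\otimes1$.*

*Proof.* The map $e\mapsto1\otimes e$ splits (4) over $k$. So every Atiyah class vanishes in $D(k_X)$, and (a) follows. For (b), compose $\mathrm{at}_{\mathfrak g\otimes E}$ with evaluation $V\otimes\mathfrak g\otimes E\to E$. The composite vanishes in $D(k_X)$. By the Leibniz rule it is
$$v\otimes w\mapsto\langle e^i,[e_i,v]\rangle w+\rho_vw=-\chi(v)w+\rho_vw.\qquad∎$$

**Lemma 3.** *We have $\mathbf da_n=0$ in $H^n(X,\Omega^{n+1})$.*

*Proof.* We may assume $n+1\le d$, so that $n+1$ is invertible. Choose a cover $Y$ of the final sheaf and a frame of $T$ over $Y$. Let $g_{ij}$ be the transition matrices on the powers of $Y$. Up to sign, $a_n$ is represented by the normalized Čech cocycle
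$$c_n=\operatorname{tr}(g_{n0}\,\mathbf dg_{01}\cdots\mathbf dg_{n-1,n}).\tag{5}$$

Let $M_\bullet(I)$ be the normalized chain complex of the simplicial set $n\mapsto I^{n+1}$. Operations on $M_\bullet$ that are natural in $I$ act on normalized Čech cochains. Connes' operator
$$B(i_0,\dots,i_n)=\sum_r(-1)^{nr}(i_r,\dots,i_n,i_0,\dots,i_r)$$
is such an operation, and it anticommutes with the boundary. Each $M_n$ is a projective functor, and $M_\bullet(I)$ is exact in positive degrees. By acyclic models, $B$ is naturally null-homotopic. Hence $c_{n+1}\circ B$ is a coboundary. Cyclicity of the trace gives
$$c_{n+1}\circ B=(n+1)\operatorname{tr}(\mathbf dg_{01}\cdots\mathbf dg_{n0})=\pm(n+1)\,\mathbf dc_n.\qquad∎$$

## 4. The Kashiwara–Vergne equations with bounded denominators

In the completed free Lie algebra on $x,y$, let $z=\log(e^xe^y)$. Let $\mathsf E$ be the derivation that multiplies degree $n$ by $n$.

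For a Lie series $\alpha$, define associative series $\partial_x\alpha$ and $\partial_y\alpha$ by $\alpha=(\partial_x\alpha)x+(\partial_y\alpha)y$. When $x$ varies in a direction $v$, the derivative of $\alpha$ is $(\partial_x\alpha)(\operatorname{ad}x,\operatorname{ad}y)v$.

A pair $(\alpha,\beta)$ defines a derivation $u$ and a series of cyclic words:
$$u(x)=[x,\alpha],\quad u(y)=[y,\beta],\quad \operatorname{div}u=\operatorname{tr}(x\,\partial_x\alpha+y\,\partial_y\beta).$$
Put $\psi(s)=sh'(s)$ and $Z_N=\mathbb Z[1/(N+1)!]$, where $N\ge1$. By Dynkin's formula, $z$ is defined over $Z_N$ through degree $N+1$.

**Proposition 4.** *There are Lie polynomials $\alpha,\beta$ over $Z_N$, with $\beta$ having no linear term, such that*
$$(\mathsf E-u)z=z\quad\text{through degree }N+1,\tag{6}$$
$$\operatorname{div}u=\operatorname{tr}\big(\psi(x)+\psi(y)-\psi(z)\big)\quad\text{through degree }N.\tag{7}$$

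*Proof.* We use three published results.

* There is a rational Drinfeld associator $\Psi$, with coupling constant $1$, whose degree $n$ part has only primes $\le n+1$ in its denominators [APS, main theorem].
* Put $U_1=\Psi(x,-x-y)$ and $U_2=e^{-(x+y)/2}\Psi(y,-x-y)$. The automorphism $F:x\mapsto U_1xU_1^{-1}$, $y\mapsto U_2yU_2^{-1}$ solves the Kashiwara–Vergne problem. That is, $F(z)=x+y$, and the Jacobian of $F$ has the form $\operatorname{tr}(r(x+y)-r(x)-r(y))$ [AET, Theorem 2.1].
* For such an $F$, the derivation $u=\mathsf E-F^{-1}\mathsf EF$ has divergence $\operatorname{tr}(\tilde\psi(x)+\tilde\psi(y)-\tilde\psi(z))$, for a series $\tilde\psi$ with even part $\psi$ [AT, §§5–6]. Here the linear terms $x$ in $\alpha$ and $y$ in $\beta$, which do not affect the derivation, are omitted.

This $u$ satisfies (6) in all degrees, because $F(z)=x+y$. Apart from the omitted terms, it is given by
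$$\alpha=F^{-1}\big(\mathsf E(U_1)U_1^{-1}\big),\qquad\beta=F^{-1}\big(\mathsf E(U_2)U_2^{-1}\big).$$
Through degree $N$, the $U_i$ are defined over $Z_N$, and hence so are the unipotent maps $F^{\pm1}$ and the associative series $\alpha,\beta$. The free Lie ring is a direct summand of the free associative ring, so $\alpha,\beta$ are also defined over $Z_N$ as Lie series through degree $N$.

Let $\sigma$ be the involution $x\mapsto-y$, $y\mapsto-x$. It sends $z$ to $-z$. The derivation $\sigma u\sigma$ is given by $(\sigma\beta,\sigma\alpha)$. It satisfies (6) and has divergence $\sigma(\operatorname{div}u)$. Averaging it with $u$ replaces $\tilde\psi$ by its even part, which gives (7).

Now $\beta$ has linear term $cx$ with $c\in Z_N$. The pair $(z-x,z-y)$ defines the derivation $[-,z]$, which kills $z$ and has divergence $\operatorname{tr}(z-x-y)=0$. Subtract $c$ times this pair and truncate at degree $N$. The resulting identities hold over $Z_N$, because Lie polynomials and cyclic words form free modules. ∎

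## 5. Cup and cap products

Say that $\Omega^n[n]\subset A$ has *weight* $n$. Consider the following hypothesis.

**(H)** $N\ge1$, $(N+1)!$ is invertible, $d\le N+1$, and
$$H^{a+b-q}(X,\Omega^a\otimes\Omega^b\otimes\Lambda^qT)=0\quad\text{whenever }a+b-q>N.$$

It holds in both cases of Theorem A. We allow $d=N+1$ for use in §6. Under (H), the ring $\mathbb H^0(X,A)$ vanishes in weights above $N$, so $\tau$ is defined by truncation. It is a unit, so $\Theta^\bullet$ and $\Theta_\bullet$ are isomorphisms.

**Proposition 5.** *Under (H), $\Theta^\bullet$ and $\Theta_\bullet$ intertwine the cup and cap products in $D(k_X)$.*

*Proof.* Put $A_2=A\otimes A$. Taking morphisms in $\mathcal V$, form the commutative ring $R=\operatorname{Hom}(\mathcal O,A_2)$ and the Lie algebra $\mathfrak l=\operatorname{Hom}(\mathcal O,A_2\otimes\mathfrak g)$. Both are graded by the weight in $A_2$.

By (H) and the vanishing of negative Ext groups, a morphism $A\to A_2$ has only components that raise weight by $0,\dots,N$. In particular, $R$ lives in weights $0,\dots,N$, and $\mathfrak l$ lives in weights $1,\dots,N+1$.

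Coevaluation $\mathcal O\to V\otimes\mathfrak g$ gives an element $x\in\operatorname{Hom}(\mathcal O,A\otimes\mathfrak g)$. Its two copies give $x,y\in\mathfrak l$. We evaluate Lie polynomials in $\mathfrak l$. We evaluate cyclic words in $R$, by applying $\operatorname{ad}$ and $\operatorname{Tr}$. By the weight bounds, (6) and (7) become exact identities.

The trace on $T[-1]$ is minus the trace on $T$. Hence $\operatorname{Tr}((\operatorname{ad}x)^n)=-a_n$, and
$$\tau=\exp\big(\operatorname{Tr}h(\operatorname{ad}x)-\lambda\chi(x)\big).\tag{8}$$

*Step 1: the untwisted product.* Transport the cup product along $\mathrm{hkr}^\bullet$ to an associative product $m:S\otimes S\to S$ in $\mathcal V$. It is a coalgebra map by §2. So its transpose $\Delta:A\to A_2$ is an algebra map. We claim that
$$(\Delta\otimes1)x=z.\tag{9}$$

Give $\operatorname{Hom}(\mathcal O,A\otimes S)$ and $\operatorname{Hom}(\mathcal O,A_2\otimes S)$ the products induced by $m$. By Lemma 1, $\mathfrak l$ is a Lie subalgebra of the second ring. By the formula for $\mathrm{hkr}^\bullet$, the coevaluation of $A$ is $e^x=\sum_{n\le d}x^n/n!$, and $x^{d+1}=0$. By the definition of the transpose, $(\Delta\otimes1)e^x=e^xe^y$.

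Since $\Delta\otimes1$ is a ring map, the element $z'=(\Delta\otimes1)x$ satisfies $e^{z'}=e^xe^y$ and $z'^{\,d+1}=0$. Modulo weights above $N+1$ we may take logarithms, and we get $z'=z$. As $\mathfrak l$ has no higher weights, (9) follows.

*Step 2: the twisted product.* Define
$$\Phi=\kappa\cdot\Delta:A\to A_2,\qquad\kappa=(\tau\otimes\tau)\,\Delta(\tau)^{-1}\in R.$$
The cup product transported by $\Theta^\bullet$ is the transpose of $\Phi$. By (2), the transported cap product is
$$S\otimes A\to A,\qquad \xi\otimes f\mapsto(\langle\xi,-\rangle\otimes1)\Phi(f).\tag{10}$$

Write $\Phi=\sum_{n=0}^N\Phi_n$, where $\Phi_n$ raises weight by $n$. The map $\Phi_0$ is the algebra map $x\mapsto x+y$. It gives the wedge product and the ordinary contraction. We must show that $\Phi-\Phi_0$ contributes zero in $D(k_X)$.

Since $\chi(z)=\chi(x)+\chi(y)$, equations (8) and (9) give
$$\log\kappa=\operatorname{Tr}\big(h(\operatorname{ad}x)+h(\operatorname{ad}y)-h(\operatorname{ad}z)\big).\tag{11}$$

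*Step 3: a homotopy formula.* Let $\rho^x,\rho^y:\mathfrak g\otimes A_2\to A_2$ be the actions on the first and second factors. They are actions by derivations. Equivariance of coevaluation gives $(\rho^x_v\otimes1)x=[x,v]$, while $(\rho^x_v\otimes1)y=0$. The same holds with $x$ and $y$ exchanged.

Write $\alpha=\alpha^ie_i$ and $\beta=\beta^ie_i$ for the elements of $\mathfrak l$ given by Proposition 4. Then
$$u=\alpha^i\rho^x_{e_i}+\beta^i\rho^y_{e_i}$$
is a derivation of $A_2$, with $u(x)=[x,\alpha]$ and $u(y)=[y,\beta]$. By the chain rule, $\rho^x_{e_i}(\alpha^i)$ is the trace of $v\mapsto(\partial_x\alpha)[x,v]$, and similarly for $\beta$. Hence, as morphisms $A_2\to A_2$,
$$(u+\operatorname{div}u)G=\rho^x_{e_i}(\alpha^iG)+\rho^y_{e_i}(\beta^iG).\tag{12}$$

Let $\mathsf E$ act on $A$ and $A_2$ by weight. Both $(\mathsf E-u)\Delta$ and $\Delta\mathsf E$ are derivations along $\Delta$. They agree on $V$ by (6) and (9). The products $V^{\otimes n}\to\Omega^n[n]$ are split epimorphisms, so
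$$(\mathsf E-u)\Delta=\Delta\mathsf E.$$

By cyclicity of the trace, $u$ kills $\operatorname{Tr}h(\operatorname{ad}x)$ and $\operatorname{Tr}h(\operatorname{ad}y)$. So (6), (7) and (11) give
$$(\mathsf E-u)\log\kappa=\operatorname{Tr}\big(\psi(\operatorname{ad}x)+\psi(\operatorname{ad}y)-\psi(\operatorname{ad}z)\big)=\operatorname{div}u.$$
The last two displays together yield
$$\mathsf E\Phi-\Phi\mathsf E=(u+\operatorname{div}u)\Phi.$$

The left side is $\sum n\Phi_n$, and $1,\dots,N$ are invertible. Let $\alpha_r,\beta_r$ denote the parts of degree $r$. Using (12), we obtain
$$\Phi-\Phi_0=\rho^x\circ H_1+\rho^y\circ H_2,\tag{13}$$
where $H_1,H_2:A\to\mathfrak g\otimes A_2$ are
$$H_1=\sum_{1\le r\le n\le N}\tfrac1n\,\alpha_r\Phi_{n-r},\qquad H_2=\sum_{1\le r\le n\le N}\tfrac1n\,\beta_r\Phi_{n-r}.$$
Since $\beta$ is a sum of brackets, $(\chi\otimes1)H_2=0$.

*Step 4: passage to $D(k_X)$.* The transpose of the action on $A$ is minus the action on $S$. So the transposes of the two terms in (13) factor through $\mathrm{at}_S\otimes1$ and $1\otimes\mathrm{at}_S$. They vanish on $S\otimes^L_kS$ by Lemma 2(a). This proves the statement for the cup product.

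In (10), the first term of (13) factors through $\mathrm{at}_S\otimes1$, so it vanishes on $S\otimes_k^LA$. The second term has the form $\rho_A\circ H'$, where $H':S\otimes A\to\mathfrak g\otimes A$ satisfies $(\chi\otimes1)H'=0$. It vanishes by Lemma 2(b). This proves the statement for the cap product. ∎

## 6. The remaining operations

**Proposition 6.** *Under (H), $\Theta_\bullet B=\mathbf d\Theta_\bullet$, and the Lie derivatives correspond. If $\Omega^d\cong\mathcal O$, then $\Theta^\bullet$ also preserves the bracket.*

*Proof.* The class $\tau$ is a polynomial in the $a_n$, so $\mathbf d\tau=0$ by Lemma 3. Regard $\tau$ as a morphism $k_X\to A$. The Leibniz rule shows that $\mathbf d$ commutes with $\tau\wedge-$ in $D(k_X)$. Together with (3), this gives the first assertion. The second follows from (1) and Proposition 5.

Let $b_1,b_2:S\otimes_k^LS\to S[-1]$ be the Schouten bracket and the transported Gerstenhaber bracket. By (1),
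$$\iota\circ(b_1\otimes1)=\iota\circ(b_2\otimes1):S\otimes_k^LS\otimes_k^LA\to A[-1].$$
A generator $\nu$ of $\Omega^d$ gives a morphism $k_X[d]\to A$, and contraction with $\nu$ is an isomorphism $S[d]\to A$. Precomposing with $\nu$ therefore gives $b_1=b_2$. ∎

### Proof of Theorem A

Only the bracket remains.

*A groupoid with a volume form.* Put $\omega=\Omega^d$ and $\mathcal O'=\bigoplus_{w\in\mathbb Z}\omega^{\otimes w}$. Let $P'_I$ be the completion of
$$P_I\otimes_{\mathcal O^{\otimes_kI}}\mathcal O'^{\otimes_kI}$$
along the kernel of its map to $\mathcal O'$. If $s$ is a local generator of $\omega$, then $\mathcal O'=\mathcal O[s^{\pm1}]$ and
$$P'_I=\mathcal O'_i[[\,t^a_{ij},\ s_j/s_i-1\,]].$$
So $P'$ is a smooth formal groupoid of dimension $d+1$ on $(X,\mathcal O')$. We mark its associated objects with primes.

The complexes $\mathcal D'$, $S'$ and $A'$ are graded by total degree in $s$, compatibly with brackets and HKR maps. Let a subscript $0$ denote degree zero. We have $\Omega'^1=\mathcal O'\otimes\Omega'^1_0$ and an exact sequence
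$$0\to\Omega^1\to\Omega'^1_0\to\mathcal O\to0,\tag{14}$$
in which $s^{-1}\mathbf ds\mapsto1$. The inclusion $A\to A'$ commutes with $\mathbf d$, by naturality of $B$.

Write $\mathrm{vol}_s$ for $s$ regarded as a $d$-form. The form $\nu_0=s^{-1}\mathrm{vol}_s$ is independent of $s$, and
$$\nu=\mathbf d\nu_0=-s^{-1}\mathbf ds\wedge\nu_0$$
generates $\Omega'^{d+1}$.

The groupoid $P'$ satisfies (H). Indeed, $d+1\le N+1$. In case (i), the sheaves in (H) are direct sums of vector bundles over $\mathcal O$. In case (ii), they are zero, because $a+b>N$ forces $a>d+1$ or $b>d+1$. By Proposition 6, $\Theta'^\bullet$ preserves brackets.

*Descent.* Restriction along $P\to P'$ gives maps $\pi:\mathcal D'_0\to\mathcal D$ and $\pi:S'_0\to S$. The first preserves composition of cochains, so both preserve brackets. They commute with the HKR maps, and the second is $A$-linear.

By (14), $T'$ has block triangular transition matrices with entries in $\mathcal O$ and diagonal blocks $g_{ij}$ and $1$. Formula (5) then shows that $\tau'$ is the image of $\tau$.

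Hence $\Theta'^\bullet$ restricts to the direct summands of degree zero, giving $\Theta'_0:S'_0\to\mathcal D'_0$. This map preserves brackets and satisfies $\pi\Theta'_0=\Theta^\bullet\pi$. So the bracket identity for $\Theta^\bullet$ holds after precomposition with $\pi\otimes\pi$. It suffices to split $\pi:S'_0\to S$ as a map of sheaves of $k$-modules.

For $\xi\in\Lambda^nT$, define $\hat\xi\in\Lambda^nT'_0$ by
$$\iota_{\hat\xi}\nu=(-1)^n\,\mathbf d(s^{-1}\iota_\xi\mathrm{vol}_s).$$
This is $k$-linear in $\xi$ and independent of $s$. Comparing the terms that contain $\mathbf ds$ gives $\pi\hat\xi=\xi$. ∎

### Proof of Corollary B

Condition (i) holds with $N=d$. For varieties this is Grothendieck's vanishing theorem. In the proper case it is the vanishing of higher direct images above the fibre dimension. Apply Theorem A with $\lambda=1/4$ and take hypercohomology.

It remains to compare with the definitions of Hochschild (co)homology by Ext and Tor. The completed bar complex $\mathcal B_n=P_{0\dots n+1}$ is a flat resolution of $\mathcal O_\Delta$ over $X\times X$, and $\mathcal C=\mathcal B\otimes_{\mathcal O_{X\times X}}\mathcal O_\Delta$ [Ye]. Contracting the first inner indices at $0$ gives a right action of the dg algebra $\mathcal D$ on $\mathcal B$. This action induces the isomorphism $\mathcal D\cong R\mathcal Hom_{X\times X}(\mathcal O_\Delta,\mathcal O_\Delta)$ of [Ye], and it induces the cap product on $\mathcal C$. The cup product is graded commutative on hypercohomology. So cup and cap products are the Yoneda product and its natural action. ∎

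## 7. Proof of Theorem C

### Part 1

Let $k=\mathbb F_p$ and $\Pi=\mathbb Z/p$. Let $W=k\Pi$, and let $T_0$ be the quotient of $W$ by its invariant line. Put $T=T_0\oplus k^{d-p+1}$.

The group $G=\mathbb Z\times\Pi\times k^\times$ acts on the formal completion $\hat T$ of the vector group $T$. The last two factors act linearly, with $k^\times$ acting by scalars. The generator $\theta$ of $\mathbb Z$ sends each linear function $\ell$ to $\ell+\ell^p$.

Let $X$ be the $(p-1)$-skeleton of a CW model of $BG$, with $\mathcal O=k_X$. Let $P_I$ be the local system of functions on $\hat T^I/\hat T$. This is a smooth formal groupoid satisfying (i) with $N=d$. For finite-dimensional modules, the map $\operatorname{Ext}^n_G\to\operatorname{Ext}^n_X$ is injective for $n\le p-1$ and bijective for $n<p-1$.

**Claim.** *The $p$-fold cup product $\mu:T_0^{\otimes p}[-p]\to\mathcal D$ is nonzero in $D(k_X)$.*

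The class used below is a relative of the one studied by Petrov [Pe]. The cochain algebra for $T_0$ is an equivariant retract of the one for $T$. So, in proving the claim, we may take $T=T_0$.

Let $\mathcal D(w)$ be the part of $\mathcal D$ of total order $w$. Since $\Lambda^pT=0$, the complex $\mathcal D(p)$ is an exact sequence
$$0\to\Gamma^pT\to\mathcal D(p)^2\to\dots\to\mathcal D(p)^p=T^{\otimes p}\to0.$$
Here $\mathcal D(p)^n$ is the sum of the tensor products of divided powers $\Gamma^{w_1}T\otimes\dots\otimes\Gamma^{w_n}T$ with $w_i\ge1$ and $\sum w_i=p$. Let $\gamma\in\operatorname{Ext}^{p-2}(T^{\otimes p},\Gamma^pT)$ be the class of this sequence.

The subcomplex $\mathcal D(1)\oplus\mathcal D(p)$ is $G$-stable and quasi-isomorphic to $T[-1]$. On it, $\theta-1$ is, up to sign, the map $\mathrm{Fr}:\Gamma^pT\to T$ dual to $\ell\mapsto\ell^p$. Thus $\mu=j\circ c$, where
$$c=\pm\, e\times(\mathrm{Fr}\circ\gamma)\in\operatorname{Ext}^{p-1}_G(T^{\otimes p},T)$$
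and $e$ generates $H^1(\mathbb Z,k)$. The map $j$ is a split monomorphism, since $\dim T<p$. By the Künneth formula, it suffices to show that $\mathrm{Fr}\circ\gamma$ is nonzero over $\Pi$.

For $p=2$, both $\gamma$ and $\mathrm{Fr}$ are isomorphisms. Let $p$ be odd. For $1\le w<p$, the group $\Pi$ permutes the monomials of $\mathrm{Sym}^wW$ freely. Free $k\Pi$-modules are injective, so
$$\Gamma^wT\cong\mathrm{Sym}^wW/\mathrm{Sym}^{w-1}W$$
is projective for $2\le w<p$. Hence $\mathcal D(p)^n$ is projective for $2\le n<p$. By dimension shifting, $\mathrm{Fr}\circ\gamma=0$ would force $\mathrm{Fr}$ to factor through a projective module.

The invariants of a projective module are norms, and the norm acts as zero on $T$. So $\mathrm{Fr}$ would kill all invariants. But a nonzero invariant $v\in T$ satisfies $\mathrm{Fr}(v^{\otimes p})=v$. This proves the claim.

Now return to general $d$, and suppose there is an algebra isomorphism $S\to\mathcal D$.

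If $p$ is odd, the central subgroup $k^\times$ acts on $T$ by a nontrivial character, so $\operatorname{Ext}^1_X(T,k)=0$. A map $T[-1]\to\mathcal D$ is then determined by its effect on the first cohomology sheaf. After composing with an automorphism of $S$ induced by one of $T$, our isomorphism restricts to $j$. Since $\Lambda^pT_0=0$, this gives $\mu=0$, a contradiction.

If $p=2$, then $T$ is a trivial local system, and the claim gives a class in $\mathbb H^1(X,\mathcal D)$ with nonzero square. But $X$ is a graph, so every degree-one element of $\mathbb H^\bullet(X,S)=H^\bullet(X,k)\otimes\Lambda T$ has square zero. This is again a contradiction. ∎

### Part 2

Take $\mathbb P^1\times\mathbb P^1$ in characteristic $2$, with coordinates $s,t$, and blow up the four points of $\{0,\infty\}^2$. Then blow up the point $s/t=1$ above $(0,0)$ and the point $st=1$ above $(0,\infty)$. Call the result $X$.

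The infinitesimal automorphisms of a point blow-up of a smooth surface are those of the surface that fix the point. So those of $X$ are the maps $(s,t)\mapsto(as,at)$ with $a^2=1$. Taking $a=1+\epsilon$ modulo $\epsilon^2$ gives a vector field $v$. It does not extend modulo $\epsilon^3$, because $(1+\epsilon+c\epsilon^2)^2=1+\epsilon^2$ there.

The complex $\mathcal K$ in Lemma 1 is defined in every characteristic. The class of $v\cup v$ in $\mathbb H^2(X,\mathcal K)=H^1(X,T)$ is the obstruction to finding an operator $v_2$ that makes $1+\epsilon v+\epsilon^2v_2$ an automorphism. It is therefore nonzero.

We have $\mathcal D=\mathcal O\oplus\mathcal D^{\ge1}$, and $\mathcal D^{\ge1}/\mathcal K$ has cohomology sheaves only in degrees $\ge2$. Hence $\mathbb H^2(X,\mathcal K)$ injects into $HH^2(X)$, and $v\cup v\ne0$. On the other hand, $H^1(X,\mathcal O)=0$, so every degree-one element of $\bigoplus H^i(X,\Lambda^jT)$ has square zero. ∎
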